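\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{L^{\rm cl}}
\newcommand{\cE}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Lieb-Thirring inequalities below $3/2$]{Sharp Lieb-Thirring Inequalities below the Exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\ge2$ there is a $\gamma_d<3/2$ such that the Lieb-Thirring inequality holds with the classical constant $\Lc_{\gamma,d}$ for all $\gamma\ge\gamma_d$. For $\gamma=1$ we obtain the classical constant up to a gradient term, and we show that $L_{1,d}/\Lc_{1,d}\to1$ as $d\to\infty$.
\end{abstract}
\maketitle

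\setcounter{section}{-1}
\section{Introduction}

For a real-valued function $V$ on $\R^d$ put $H_V=-\Delta-V$. We denote by $L_{\gamma,d}$ the best constant in the inequality of Lieb and Thirring \cite{LT}\footnote{We write $x_\pm=\max(\pm x,0)$, $x\wedge y=\min(x,y)$ and $x\vee y=\max(x,y)$.}
\begin{equation}\label{LT}
\tr (H_V)_-^\gamma\le L_{\gamma,d}\int_{\R^d}V_+^{\gamma+\frac d2}\,dx\,.
\end{equation}
By Weyl's asymptotic formula it cannot be smaller than the classical constant
\[
\Lc_{\gamma,d}=\int_{\R^d}(1-|\xi|^2)_+^\gamma\,\frac{d\xi}{(2\pi)^d}
=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+\frac d2+1)}\,.
\]
The ratio $L_{\gamma,d}/\Lc_{\gamma,d}$ does not increase with $\gamma$ \cite{AL}. Hence the exponents for which
\begin{equation}\label{eq}
L_{\gamma,d}=\Lc_{\gamma,d}
\end{equation}
form a half-line, and one would like to know where it begins.

For $d=1$ it begins exactly at $3/2$ \cite{LT,AL}. Laptev and Weidl \cite[Theorem 3.1]{LW} proved \eqref{eq} for $\gamma\ge3/2$ in all dimensions, and they allowed operator-valued potentials. If $x=(z,y)\in\R^k\times\R^{d-k}$, their theorem, applied in the variable $z$, gives the lifting inequality
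\begin{equation}\label{lift}
\tr(H_V)_-^\gamma\le\Lc_{\gamma,k}\int_{\R^k}\tr\big(-\Delta_y-V(z,\cdot)\big)_-^{\gamma+\frac k2}\,dz\,,\qquad\gamma\ge3/2\,.
\end{equation}
Here $\Lc_{\gamma,k}\Lc_{\gamma+k/2,d-k}=\Lc_{\gamma,d}$. In the opposite direction, \eqref{eq} is false for $\gamma<1$ in every dimension \cite{HR}. For $d=2$ numerical computations show that it fails up to $\gamma\approx1.165$ \cite{LT,FGL}. For $d\ge3$ Lieb and Thirring conjectured that it holds at $\gamma=1$.

Below $3/2$ the upper bounds on $L_{\gamma,d}$ were improved in \cite{HLW,DLL,FHJN,CR}. Recently Read and Schulz \cite{RS} found the sharp constant $\frac2{\sqrt3}\Lc_{1,1}$ for $\gamma=d=1$, including operator-valued potentials. Together with \eqref{lift} their result gives
\begin{equation}\label{lift1}
\tr(H_V)_-\le\frac2{\sqrt3}\,\Lc_{1,k}\int_{\R^k}\tr\big(-\Delta_y-V(z,\cdot)\big)_-^{1+\frac k2}\,dz
\end{equation}
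and $L_{1,d}\le\frac2{\sqrt3}\Lc_{1,d}$. The remaining one-dimensional cases $1/2<\gamma<3/2$ are settled in the preprints \cite{O1,O2}, the second of which treats matrix potentials. By lifting one obtains
\[
L_{\gamma,d}\le2\Big(\frac{2\gamma-1}{2\gamma+1}\Big)^{\gamma-\frac12}\Lc_{\gamma,d}\,,\qquad 1\le\gamma<3/2\,.
\]
This factor is larger than one and does not depend on $d$. To our knowledge \eqref{eq} has not been established for any $\gamma<3/2$ in any dimension.

Our main result is that the threshold $3/2$ is specific to $d=1$:
\begin{quote}
\emph{For every $d\ge2$ there exists $\gamma_d<3/2$ such that $L_{\gamma,d}=\Lc_{\gamma,d}$ for all $\gamma\ge\gamma_d$} (Theorem \ref{main}).
\end{quote}

We do not reach the conjectured endpoint $\gamma=1$, but we prove two results there. The first concerns orthonormal functions $u_1,\dots,u_N\in H^1(\R^d)$ with the density $\rho=\sum|u_n|^2$. For all $d\ge1$ we show in Theorem \ref{kin} that
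\begin{equation}\label{TFW}
\sum_{n=1}^N\int|\nabla u_n|^2dx\ge K_d\int\rho^{1+\frac2d}\,dx-C_d\int|\nabla\sqrt\rho|^2\,dx\,,
\end{equation}
where $K_d=\frac{4\pi d}{d+2}\Gamma(1+\frac d2)^{2/d}$ is the Thomas-Fermi constant. The conjecture says that the last term can be omitted if $d\ge3$. Nam \cite{N} and Seiringer and Solovej \cite{SS} proved \eqref{TFW} with $(1-\epsilon)K_d$ in place of $K_d$ and with a gradient coefficient which diverges as $\epsilon\to0$. The second result (Theorem \ref{high}) is that $L_{1,d}<\frac2{\sqrt3}\Lc_{1,d}$ for all $d\ge3$, and that
\begin{equation}\label{large}
L_{\gamma,d}\le\big(1+Cd^{-1/2}\big)\Lc_{\gamma,d}\,,\qquad\gamma\ge1\,,
\end{equation}
with an absolute constant $C$. In contrast to \cite{LW}, all our results concern scalar potentials without magnetic fields. We give no numerical value for $\gamma_d$.

To prove the main result we cut the range of $V$ into layers $[r^j,r^{j+1}]$. In section 1 we show that, if $\gamma$ is lowered from $3/2$ to $3/2-\epsilon$, then the contribution of one layer to the difference between the Riesz mean and its classical value changes by at most $C\epsilon$ times a mean square oscillation of $V$ near that layer. In section 2 we show that for $d\ge2$ the inequality of \cite{LW} has a remainder which dominates the sum of these oscillations. The two facts are combined in section 3.

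Both steps use sum rules of the kind introduced by Harrell and Stubbe \cite{HS1,HS2}, see also \cite{LP}. They also use Stubbe's observation \cite{St} that such sum rules control the dependence of Riesz means on the coupling constant.

\section{Sum rules and two-sided estimates for periodic operators}

\subsection{Notation and a priori bounds}
In this section $d\ge1$. Potentials and weights are real functions on the torus $(\R/\ell\mathbb Z)^d$. Integrals and the $L^2$-norm $\|\cdot\|$ refer to one period cell. The symbols $C$ and $\lesssim$ involve constants which depend only on $d$, and in particular not on $\ell$. We assume throughout that $|V|\le2$.

Let $E_a$ and $u_a$ be the eigenvalues and normalized eigenfunctions of $H=H_V$ with the Bloch conditions $u(x+\ell m)=e^{i\ell\theta\cdot m}u(x)$, $m\in\mathbb Z^d$. \emph{All sums over $a,b$ and all Hilbert-Schmidt norms include the average over the quasi-momentum $\theta$.} We write $A_{ab}=\langle u_a,Au_b\rangle$ and $\lambda_a=(E_a)_-$. We let $\lambda_a^0$ be $1$ if $E_a<0$ and $0$ otherwise. Put
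\begin{gather*}
n_s=n_s[V]=\sum_a\lambda_a^s|u_a|^2,\qquad \rho_s=s\,n_{s-1},\qquad W_s(v)=\Lc_{s,d}\,v_+^{s+\frac d2},\\
R_s(V)=\int n_s,\qquad D_s(V)=R_s(V)-\int W_s(V)\,.
\end{gather*}
For $s\ge1$ the functional $R_s$ is convex, and $\rho_s$ is a subgradient.

On $\R^d$ the operator $e^{-H/2}$ maps $L^2$ to $L^\infty$, by domination by the free heat kernel. It maps $L^\infty$ to $W^{1,\infty}$, by Duhamel's formula. Hence the negative spectral projection of $H$ is bounded from $L^2$ to $W^{1,\infty}$, which means that
\begin{equation}\label{pw}
\sum_{E_a<0}\big(|u_a(x)|^2+|\nabla u_a(x)|^2\big)\le C\,.
\end{equation}
In particular $n_s$ and $\nabla n_s$ are bounded.

If $V$ is Lipschitz, then also
\begin{equation}\label{grad}
\|\nabla n_s\|\lesssim\|\nabla V\|\,,\qquad1\le s\le4\,.
\end{equation}
Indeed, $(\partial_jV)_{ab}=(E_a-E_b)(\partial_j)_{ab}$. So for any function $\psi$, by \eqref{pw},
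\begin{align*}
\Big|\int\psi\,\partial_jn_s\Big|&=\Big|\sum_{a,b}\psi_{ba}(\partial_j)_{ab}(\lambda_b^s-\lambda_a^s)\Big|\\
&\lesssim\sum_{a,b}(\lambda_a^0+\lambda_b^0)|\psi_{ba}||(\partial_jV)_{ab}|\lesssim\|\psi\|\|\nabla V\|\,.
\end{align*}

We measure the oscillation of a function by
\[
G_M(v)=\inf_{u\in H^1}\big(\|v-u\|^2+M^{-1}\|\nabla u\|^2\big)=\Big\langle v,\frac{-\Delta}{M-\Delta}\,v\Big\rangle,\qquad G=G_1\,.
\]
This quantity does not increase when $v$ is composed with a $1$-Lipschitz function.

Fix a non-negative even Schwartz function of integral one whose Fourier transform is supported in the unit ball. Let $S$ be the convolution with this function. The symbol of $1-S$ is $O(|\xi|^2\wedge1)$, and
\begin{equation}\label{S}
\|v-Sv\|^2+\|\nabla Sv\|^2\lesssim G(v)\le\|\nabla v\|^2 .
\end{equation}

\subsection{The form $\cE$}
Let $1\le s\le3$. The error of the trapezoidal rule for the convex function $t_-^s$ is
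\begin{align*}
\Theta(E,E')&=\frac{E_-^s+(E')_-^s}2-\frac1{E'-E}\int_E^{E'}t_-^s\,dt\\
&=\frac1{2(E'-E)}\int_E^{E'}(t-E)(E'-t)(t_-^s)''\,dt\,.
\end{align*}
We claim that
\begin{equation}\label{kappa}
0\le\Theta(E_a,E_b)\le\kappa_s\,s\,(E_b-E_a)(\lambda_a^{s-1}-\lambda_b^{s-1})\,,
\end{equation}
where $\kappa_{5/4}=9/80$ and $\kappa_s=1/8$ for all other $s$.

The value $1/8$ follows from $(t-E)(E'-t)\le(E'-E)^2/4$. Let $s=5/4$. If $E_a<E_b<0$, then $(t_-^s)''$ is convex on $[E_a,E_b]$. Symmetrizing about the midpoint and using Chebyshev's integral inequality, we get \eqref{kappa} with the constant $1/12$. If $E_a<0\le E_b$, put $t=\lambda_a/(E_b-E_a)$. Then $\Theta=\lambda_a^s(\frac12-\frac t{s+1})$, and the required constant is $\frac ts(\frac12-\frac t{s+1})\le\frac{s+1}{16s}=\frac9{80}$.

For symmetric operators $A,A'$ define the non-negative form
\[
\cE(A,A')=\re\sum_{a,b}\Theta(E_a,E_b)\,\overline{A_{ab}}\,A'_{ab}\,.
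\]
Let $q_a$ be the quadratic form of $H-E_a$. Then \eqref{kappa} gives
\begin{equation}\label{Eq}
\cE(A,A)\le2\kappa_s\sum_as\lambda_a^{s-1}q_a[Au_a]\,.
\end{equation}
If $A$ is the multiplication by a Lipschitz function $\varphi$, then $q_a[\varphi u_a]=\int|\nabla\varphi|^2|u_a|^2$. Hence
\begin{equation}\label{Ephi}
\cE(\varphi,\varphi)\lesssim\|\nabla\varphi\|^2 .
\end{equation}

\subsection{A weighted sum rule}
Put $c_s=1+\frac d{2s+2}$, so that $vW_s(v)=c_sW_{s+1}(v)$. The defect in the corresponding relation between the densities is
\[
Y_s=Vn_s-c_sn_{s+1}\,.
\]

\begin{lemma}\label{virial}
Let $1\le s\le3$, let $V$ and $\varphi$ be Lipschitz, and let $|\varphi|\le1$. Then with $\Omega=\frac12(1+(S\varphi)^2)$ we have
\[
\Big|\int\varphi Y_s\Big|\le\kappa_s\int\Omega\,\nabla V\cdot\nabla\rho_s+C\big(\|\nabla V\|^2+\|\nabla\varphi\|^2\big)\,.
\]
For $s\ge2$ the first term on the r.h.s.\ can be omitted.
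\end{lemma}

\noindent{\bf Proof.}
Put $w=S\varphi$, and denote its derivatives by subscripts. Then $|w|\le1$ and $\|\nabla w\|+\|\nabla^2w\|\lesssim\|\nabla\varphi\|$. Let
\[
P_j=-i\partial_j\,,\qquad A_j=-i\big(w\partial_j+\tfrac12w_j\big)\,,\qquad f(E)=\frac{E_-^{s+1}}{s+1}\,.
\]
We sum over repeated indices $j,k$.

After conjugation by $e^{i\theta\cdot x}$, the derivatives of $H$ and $A_j$ with respect to $\theta_j$ are $2P_j$ and $w$. The divided difference of $f$ at $E_a,E_b$ equals $\Theta(E_a,E_b)-\frac12(\lambda_a^s+\lambda_b^s)$. The trace of $A_jf(H)$ is periodic in $\theta$, so its derivative in $\theta_j$ has mean zero. By first order perturbation theory this says that
\[
\frac d{2s+2}\int wn_{s+1}+\cE(A_j,P_j)=\sum_a\lambda_a^s\re\langle A_ju_a,P_ju_a\rangle\,.
\]
Since $|\nabla u_a|^2=\frac12\Delta|u_a|^2+(V+E_a)|u_a|^2$, the r.h.s.\ equals $\int w(Vn_s-n_{s+1})-\frac14\int\nabla w\cdot\nabla n_s$. Thus
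\begin{equation}\label{sumrule}
\int\varphi Y_s=\cE(A_j,P_j)+\frac14\int\nabla w\cdot\nabla n_s+\int Y_s\,(1-S)\varphi\,.
\end{equation}
By \eqref{pw} and \eqref{grad} we have $\|\nabla n_s\|+\|\nabla Y_s\|\lesssim\|\nabla V\|$. So the last two terms are $O(\|\nabla\varphi\|\|\nabla V\|)$.

To estimate the first term we introduce the bounded functions
\[
t_{jk}=\sum_as\lambda_a^{s-1}\re\big(\overline{\partial_ju_a}\,\partial_ku_a\big)\,.
\]
We have $(H-E_a)\partial_ju_a=(\partial_jV)u_a$ and $(H-E_a)w_ju_a=-(\Delta w_j)u_a-2w_{jk}\partial_ku_a$. Therefore
\begin{align*}
\sum_as\lambda_a^{s-1}q_a[A_ju_a]&=\int\Big(\tfrac12w^2\,\nabla V\cdot\nabla\rho_s+|\nabla w|^2t_{jj}+\tfrac14|\nabla^2w|^2\rho_s\Big)+Z\,,\\
Z&=-\int\Big(\tfrac12w\,\Delta w_j\,\partial_j\rho_s+2ww_{jk}t_{jk}\Big)\,.
\end{align*}
The eigenvalue equation also implies $2\partial_kt_{jk}-\frac12\partial_j\Delta\rho_s=\rho_s\partial_jV$. Testing this identity with $ww_j$ we find
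\[
Z=\int\Big(\rho_sw\,\nabla w\cdot\nabla V+2w_jw_kt_{jk}+\big(\tfrac12w_j\Delta w+w_kw_{jk}\big)\partial_j\rho_s\Big)\,.
\]
Now \eqref{pw} and \eqref{Eq} give
\[
\cE(A_j,A_j)\le\kappa_s\int w^2\,\nabla V\cdot\nabla\rho_s+C\big(\|\nabla V\|^2+\|\nabla\varphi\|^2\big)\,.
\]
For $w=1$ the same computation gives $\cE(P_j,P_j)\le\kappa_s\int\nabla V\cdot\nabla\rho_s$. It remains to use $2|\cE(A_j,P_j)|\le\cE(A_j,A_j)+\cE(P_j,P_j)$. The last assertion follows from \eqref{grad}.\qed

\subsection{Riesz means of higher order}
Let $2\le s\le3$, and let $V,\varphi$ be as in Lemma \ref{virial}. For $\alpha\ge1$ consider
\[
F(\alpha)=\alpha^{-s-1-\frac d2}\int\varphi\,n_{s+1}[\alpha V]\,.
\]
As $\alpha\to\infty$ this tends to $\int\varphi W_{s+1}(V)$. Indeed, Weyl's formula for $R_{s+2}(\alpha(V+t\varphi))$ may be differentiated at $t=0$ because of the convexity in $t$.

First order perturbation theory gives
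\[
F'(1)=(s+1)\Big(\int\varphi Y_s-\cE(\varphi,V)\Big)\,.
\]
So $|F'(1)|\lesssim\|\nabla V\|^2+\|\nabla\varphi\|^2$ by Lemma \ref{virial} and \eqref{Ephi}. If we apply this bound to $V(\cdot/\sqrt\alpha)$ and $\varphi(\cdot/\sqrt\alpha)$, which have the period $\sqrt\alpha\,\ell$, it turns into $|F'(\alpha)|\lesssim\alpha^{-2}(\|\nabla V\|^2+\|\nabla\varphi\|^2)$. Integrating over $\alpha$ we conclude that
\begin{equation}\label{anchor}
\Big|\int\varphi\,\big(n_{s+1}-W_{s+1}(V)\big)\Big|\lesssim\|\nabla V\|^2+\|\nabla\varphi\|^2,\qquad2\le s\le3\,.
\end{equation}

As a consequence, every measurable $V$ with $|V|\le2$ satisfies
\begin{equation}\label{D3}
|D_3(V)|\lesssim G(V)\,.
\end{equation}
To see this put $U=SV$, $g=V-U$ and $\psi=\rho_3[U]-W_3'(U)$. The second derivative of $R_3(U+tg)$ is at most $C\sum(\lambda_a^0+\lambda_b^0)|g_{ab}|^2\lesssim\|g\|^2$. Hence
\[
D_3(V)=D_3(U)+\int\psi\,(1-S)V+O(\|g\|^2)\,.
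\]
The integral is $O(\|\nabla\psi\|\,G(V)^{1/2})$. Now \eqref{D3} follows from \eqref{anchor}, \eqref{grad} and \eqref{S}.

\subsection{High frequencies of the density}
From now on $\eta=1/200$. Let $V\le1+3\eta$ be Lipschitz and put $k_0=\sqrt{1+4\eta}$. Let $\Pi$ be the projection onto the frequencies $|\xi|>2k_0$. We show that
\begin{equation}\label{band}
\|\Pi\nabla\rho_{5/4}\|\lesssim\|\nabla V\|\,.
\end{equation}

Let $\chi=\chi(-i\nabla)$ have a smooth real symbol which vanishes for $|\xi|^2\le1+\frac72\eta$ and equals $1$ for $|\xi|\ge k_0$. If $E_a<0$, then
\[
\|\chi u_a\|_{H^1}^2\lesssim q_a[\chi u_a]=\langle\chi u_a,[\chi,V]u_a\rangle\,.
\]
Let $V_k$ be the coefficients of $V$ in the orthonormal Fourier basis. It follows that
\[
\sum_{E_a<0}\|\chi u_a\|^2_{H^1}\lesssim\|[\chi,V]\|_{\rm HS}^2
=\sum_k|V_k|^2\int_{\R^d}|\chi(\xi+k)-\chi(\xi)|^2\frac{d\xi}{(2\pi)^d}\lesssim\|\nabla V\|^2.
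\]
If $\psi=\Pi\psi$ is a real function, then $(1-\chi)\psi(1-\chi)=0$. Therefore
\[
\langle u_a,\psi\,\partial_ju_a\rangle=\langle\chi u_a,\psi\,\partial_ju_a\rangle+\langle\psi(1-\chi)u_a,\partial_j\chi u_a\rangle\,.
\]
Moreover, $\sum_{E_a<0}\|\psi\,\partial_ju_a\|^2\lesssim\|\psi\|^2$ by \eqref{pw}, and $\|\psi(1-\chi)\|_{\rm HS}\lesssim\|\psi\|$. The Cauchy-Schwarz inequality gives $|\int\psi\,\partial_j\rho_{5/4}|\lesssim\|\psi\|\|\nabla V\|$, which is \eqref{band}.

\subsection{Almost constant potentials}
For $s<2$ the term $\nabla V\cdot\nabla\rho_s$ in Lemma \ref{virial} is not controlled by \eqref{grad}. We shall evaluate it at the maximizer of a penalized functional, where $\rho_s$ is known. The argument works for $s=5/4$ because $8\kappa_{5/4}<1$. Different estimates for perturbations of a constant potential were obtained in \cite{FLLS}.

\begin{theorem}\label{narrow}
{\rm(i)} If $V$ is measurable and $|V-1|\le\eta$, then $|D_{5/4}(V)|\lesssim G(V)$.

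{\rm(ii)} If $U$ and $\varphi$ are Lipschitz, $|U-1|\le\eta$ and $|\varphi|\le1$, then
\[
\Big|\int\varphi\,\big(n_1[SU]-W_1(SU)\big)\Big|\lesssim\|\nabla U\|^2+\|\nabla\varphi\|^2.
\]
\end{theorem}

\noindent{\bf Proof.}
We treat simultaneously the two cases
\[
(s,B,\Lambda)=(5/4,\,{\rm id},\,2k_0)\qquad\text{and}\qquad(s,B,\Lambda)=(1,\,S,\,1)\,.
\]
Put $m=1-3\eta$ and $W=W_s$. In both cases
\begin{equation}\label{margin}
2\kappa_s\Lambda^2/m<0.94\,.
\end{equation}

Let $V=BV_1$, where $V_1$ is Lipschitz and $|V_1-1|\le3\eta$. We use the identity
\[
n_s-W_s(V)=\frac{Y_s}V+\frac{c_sY_{s+1}}{V^2}+\frac{c_sc_{s+1}}{V^2}\big(n_{s+2}-W_{s+2}(V)\big)\,.
\]
To the first term we apply Lemma \ref{virial} with the weight $m\varphi/V$. The other two are covered by the last assertion of that lemma and by \eqref{anchor}. Since $\nabla\rho_s$ is bounded, we have
\[
\|B(\Omega\nabla\rho_s)-\Omega B\nabla\rho_s\|\lesssim\|\nabla\Omega\|\lesssim\|\nabla\varphi\|+\|\nabla V_1\|\,.
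\]
As $0\le\Omega\le1$, we obtain
\begin{equation}\label{a}
\Big|\int\varphi\,(n_s-W(V))\Big|\le\frac{\kappa_s}m\|\nabla V_1\|\,\|\nabla B\rho_s\|+C\big(\|\nabla V_1\|^2+\|\nabla\varphi\|^2\big)\,.
\end{equation}

Now fix a Lipschitz function $U$ with $|U-1|\le\eta$, and put $V_0=BU$, $y=\|\nabla U\|$. For $\mu\ge1$ and measurable $g$ with $|g|\le2\eta$ define
\begin{align*}
\Phi(g)&=R_s(V_0+Bg)-\int\big(W(V_0)+W'(V_0)Bg\big)-\mu\|g\|^2,\\
h_g&=B\big(\rho_s[V_0+Bg]-W'(V_0)\big)\,.
\end{align*}
By \eqref{pw} the function $h_g$ is Lipschitz and $|h_g|\le C$. If $g$ is Lipschitz, then
\begin{equation}\label{b}
\|\nabla h_g\|\le\Lambda\|h_g\|+C(y+\|\nabla g\|)\,.
\end{equation}
This is obvious for $B=S$, and it follows from \eqref{band} for $B={\rm id}$.

Let $\mu$ be so large that $|h_g|/2\mu\le2\eta$ for all $g$. The convexity of $R_s$ yields
\begin{equation}\label{c}
\Phi(h_g/2\mu)\ge\Phi(g)+\mu\,\|g-h_g/2\mu\|^2.
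\end{equation}
By Rellich's theorem the eigenvalues $E_a$ are weak-$*$ continuous in the potential. So $\Phi$ attains its maximum at some $g$. By \eqref{c} we have $g=h_g/2\mu$, and in particular $g$ is Lipschitz.

Put $x=\|\nabla g\|$ and $z=\|g\|$. In the next two displays the constants do not depend on $\mu$. For large $\mu$, \eqref{b} and the definition of $h_g$ give
\[
x\le(\Lambda+C/\mu)z+Cy/\mu\,,\qquad\|\nabla B\rho_s[V_0+Bg]\|\le2\mu x+Cy\,.
\]
Using \eqref{a} with $V_1=U+g$ and $\varphi=1$, we find
\begin{align*}
\max\Phi&\le D_s(V_0+Bg)+(C-\mu)z^2\\
&\le\frac{\kappa_s}m(x+y)(2\mu x+Cy)+C(x+y)^2+(C-\mu)z^2\\
&\le-\big[(1-2\kappa_s\Lambda^2/m)\mu-C\big]z^2+C\mu\,(yz+y^2)\,.
\end{align*}
In view of \eqref{margin} we can fix $\mu=\mu(d)$ such that the square bracket is at least $1$. Then
\begin{equation}\label{max}
\max\Phi\le Cy^2.
\end{equation}

Next we take $g=0$. By \eqref{a} and \eqref{b},
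\begin{equation}\label{zero}
\Big|\int\varphi\,(n_s[V_0]-W(V_0))\Big|\lesssim y\|h_0\|+y^2+\|\nabla\varphi\|^2.
\end{equation}
For $\varphi=1$ the l.h.s.\ is $|\Phi(0)|$. Hence \eqref{c} and \eqref{max} imply $\|h_0\|^2\lesssim y\|h_0\|+y^2$, that is $\|h_0\|\lesssim y$. Inserting this into \eqref{zero} we obtain (ii) in the case $s=1$, and $|D_{5/4}(U)|\lesssim y^2$ in the case $s=5/4$.

To prove (i) let $s=5/4$, $U=SV$ and $g=V-U$. Then $|g|\le2\eta$ and $y^2+\|g\|^2\lesssim G(V)$. By the convexity of $R_s$ and $W$,
\[
D_s(U)-\|h_0\|\|g\|-C\|g\|^2\le D_s(V)\le\Phi(g)+\mu\|g\|^2.
\]
The l.h.s.\ is at least $-CG(V)$, and the r.h.s.\ is at most $CG(V)$.\qed

\subsection{Cutting the range of a potential}
The functional $R_1$ is almost additive with respect to the range of $V$.

\begin{lemma}\label{cut}
Let $a,b\in[-2,2]$, $b-a\ge\eta/4$ and $U=(V\wedge b)\vee a$. Then
\[
|D_1(V)-D_1(V\wedge b)-D_1(V\vee a)+D_1(U)|\lesssim G(U)\,.
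\]
\end{lemma}

\noindent{\bf Proof.}
The four terms $W_1$ cancel pointwise, so we may replace $D_1$ by $R_1$. With $v_1=(V-b)_+$ and $v_2=-(a-V)_+$ the four potentials are $U+v_1+v_2$, $U+v_2$, $U+v_1$ and $U$.

Put $\delta=(b-a)/3$. The set where $|U-SU|\ge\delta$ has measure $O(G(U))$. By \eqref{pw} the functional $R_1$ is Lipschitz with respect to the $L^1$-norm, so we may replace $v_1$ and $v_2$ by zero on this set. After that $SU>b-\delta$ wherever $v_1\ne0$, and $SU<a+\delta$ wherever $v_2\ne0$. Hence there are Lipschitz functions $\chi_1,\chi_2$ of $SU$ with
\[
\chi_1^2+\chi_2^2=1,\qquad\chi_1v_2=\chi_2v_1=0,\qquad\|\nabla\chi_i\|^2\lesssim G(U)\,.
\]

For a potential $V'$ let $r_i(V')$ be the $\theta$-average of $\sup\big(-\tr H_{V'}\chi_i\Xi\chi_i\big)$. The supremum is taken over operators $0\le\Xi\le1$ of finite rank with range in $H^1$, and the trace is understood in the form sense. Clearly $r_i(V')\le\int\chi_i^2n_1[V']$. Together with the IMS localization formula this gives
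\[
r_1(V')+r_2(V')\le R_1(V')\le r_1(V')+r_2(V')+\int\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)n_0[V']\,.
\]
The last integral is $O(G(U))$. The number $r_i(V')$ depends only on $\chi_i^2V'$, so it drops out of our combination of four terms.\qed

\subsection{The dependence on the exponent}
Put $r=1+\eta/2$.

\begin{theorem}\label{layer}
Let $0<\epsilon\le1/8$, $\gamma=3/2-\epsilon$ and $D=D_\gamma-D_{3/2}$. If $0\le V\le r$, then
\begin{equation}\label{lay}
|D(V)-D(V\wedge1)|\lesssim\epsilon\,G(V\vee r^{-1})\,.
\end{equation}
\end{theorem}

\noindent{\bf Proof.}
Put $f(\lambda)=\lambda^\gamma-\lambda^{3/2}$ and $U=V\vee r^{-1}$. As in \cite{AL}, a representation of $f$ on $[0,2]$ as a superposition of functions $(\lambda-t)_+^s$, $t\ge0$, gives the same representation of $D(V)$ in terms of $D_s(V-t)$.

First we use $f(\lambda)=\int_0^2f''(t)(\lambda-t)_+dt$, where $\int_0^2|f''|\lesssim\epsilon$. Lemma \ref{cut}, applied to $V-t$ with $a=r^{-1}-t$ and $b=1-t$, yields
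\[
|D(V)-D(V\wedge1)-D(U)+D(U\wedge1)|\lesssim\epsilon\,G(U\wedge1)\le\epsilon\,G(U)\,.
\]
It remains to show that $|D(U')|\lesssim\epsilon\,G(U')$ whenever $|U'-1|\le\eta/2$.

For this we write, with the Beta function $\mathrm B$,
\[
f(\lambda)=\int_0^\infty k(t)(\lambda-t)_+^{5/4}dt\,,\qquad
k(t)=\frac{t^{\gamma-9/4}}{\mathrm B(\gamma-\frac54,\frac94)}-\frac{t^{-3/4}}{\mathrm B(\frac14,\frac94)}\,.
\]
The norms of $k$ in $L^1(0,2)$ and in $C^4[\frac14,2]$ are $O(\epsilon)$. By a smooth cut-off we split $k=k_1+k_2$, where $k_1=0$ for $t\ge1/2$ and $k_2=0$ for $t\le1/4$. Let $f=f_1+f_2$ be the corresponding decomposition.

For $t\le1/2$ the function $(U'-t)/(1-t)$ differs from $1$ by at most $\eta$. Theorem \ref{narrow}(i) and scaling give $|D_{5/4}(U'-t)|\lesssim G(U')$. This takes care of $f_1$.

The function $f_2$ is smooth and vanishes near zero, and $f_2^{(4)}=O(\epsilon)$ on $[0,2]$. Thus $f_2(\lambda)=\frac16\int_0^2f_2^{(4)}(t)(\lambda-t)_+^3dt$, and we apply \eqref{D3} to $U'-t$.\qed

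\medskip
\noindent{\bf Remark 1.5.}
The bound \eqref{lay} also holds for compactly supported $V$ on $\R^d$. There $D_s(V)=\tr(H_V)_-^s-\int W_s(V)$, and $G_M(v)$ stands for $G_M(v-v(\infty))$. Indeed, repeat $V$ periodically and let $\ell\to\infty$. The quantities $G$ converge. By Dirichlet-Neumann bracketing the number of negative Bloch eigenvalues stays bounded, and $R_s(V)\to\tr(H_V)_-^s$ for $s>0$.

\section{Lieb-Thirring inequalities with gradient terms}

In this section the operators act on the whole space. We denote their negative eigenvalues by $-\lambda_a$ and the normalized eigenfunctions by $u_a$. We shall use the formula
\begin{equation}\label{fisher}
\inf_{X\in C_0^\infty}\int\rho\,(\dv X+|X|^2)\,dx=-\int|\nabla\sqrt\rho|^2dx\,,\qquad\sqrt\rho\in H^1,
\end{equation}
which follows by integrating by parts and completing the square.

\subsection{A one-dimensional estimate for $\gamma\ge2$}
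Let $V\in C_0^\infty(\R)$. Let $w>0$ be smooth and constant near $\pm\infty$, and let $g'=\sqrt w$. Denote by $\mu_a$ the spectral measure of $gu_a$. Since $(H_V+\lambda_a)gu_a=-2g'u_a'-g''u_a$, we have
\[
\sum_a\Big(\lambda_a\|2g'u_a'+g''u_a\|^2-\lambda_a^2\int w|u_a|^2\Big)=\sum_a\lambda_a\int E(E+\lambda_a)\,d\mu_a(E)\,.
\]
The terms with $E=-\lambda_b$ cancel by antisymmetry in $a$ and $b$, so the r.h.s.\ is non-negative. This is the inequality of \cite{HS1,LP}. By means of
\begin{equation}\label{wu}
\int w(V-\lambda_a)|u_a|^2=\int\big(w|u_a'|^2-\tfrac12w''|u_a|^2\big)
\end{equation}
it takes the form
\begin{equation}\label{HS}
\sum_a\lambda_a\int\Big(5w|u_a'|^2+\Big(\frac{w'^2}{4w}-\frac32w''-wV\Big)|u_a|^2\Big)\ge0\,.
\end{equation}
For $w=1$ this expresses Stubbe's monotonicity in Planck's constant \cite{St}. We shall let Planck's constant decrease at a rate which depends on the position.

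\begin{theorem}\label{one}
Let $\gamma\ge2$, and let $U,X\in C_0^\infty(\R)$ be real. Then
\[
\tr\Big(-\frac{d^2}{dx^2}+\frac19(X'+X^2)-U\Big)_-^\gamma\le\Lc_{\gamma,1}\int U_+^{\gamma+\frac12}dx\,.
\]
\end{theorem}

\noindent{\bf Proof.}
By the argument of \cite{AL} it suffices to consider $\gamma=2$. Put $V=U-\frac19(X'+X^2)$ and $m(x)=\exp(\frac43\int_0^xX)$. For $0<\delta<1$ let $\beta(s)=s+\sqrt{s^2+\delta^2}$. For $0\le t\le T:=\max m$ define
\[
b=\frac{\beta(m-t)}{\beta(m)}\,,\qquad w=-\partial_t\log b=\big((m-t)^2+\delta^2\big)^{-1/2}.
\]
For each $t$ we introduce the variable $y$ by $dy=b^{-5/2}dx$. In the next two displays primes stand for $\partial_y=b^{5/2}\partial_x$. Consider $H_t=-\partial_y^2-V_t$ in $L^2(\R,dy)$, where
\[
V_t=b\,(V+q_t)\,,\qquad q_0=0\,,\qquad\partial_tq_t=b^{-1}\Big(\frac{w'^2}{4w}-\frac{w''}4\Big)\,.
\]
Time derivatives are taken at fixed $x$. Then $H_0=H_V$, and $V_t$ is smooth with compact support.

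We write the Rayleigh quotient of $H_t$ in the variable $x$ and differentiate it. With the help of \eqref{wu} this gives
\begin{align*}
\partial_t\lambda_a&=\int\Big(\tfrac52w|u_a'|^2+\tfrac52w(V_t-\lambda_a)|u_a|^2+\partial_tV_t\,|u_a|^2\Big)dy\\
&=\int\Big(5w|u_a'|^2+\Big(\frac{w'^2}{4w}-\frac32w''-wV_t\Big)|u_a|^2\Big)dy\,.
\end{align*}
By \eqref{HS} the sum $\sum\lambda_a^2$ does not decrease with $t$. Since $L_{2,1}=\Lc_{2,1}$, we obtain
\[
\tr(H_V)_-^2\le\Lc_{2,1}\int(V_T)_+^{5/2}dy=\Lc_{2,1}\int(V+q_T)_+^{5/2}dx\,.
\]

It remains to let $\delta\to0$ in
\[
q_T=\int_0^Tb^4\Big(\frac{w_x^2}{4w}-\frac{w_{xx}}4-\frac58\,\frac{w_xb_x}b\Big)dt\,.
\]
Uniformly in $\delta$ we have $b=O(w^{-1})$, $b_x/b=O(w)$, $w_x=O(w^2)$ and $w_{xx}=O(w^3)$. So the integrand is bounded, and it vanishes outside the support of $X$. For $t>m(x)$ it tends to zero. For $s=m-t>0$ we have $b\to s/m$ and $w\to1/s$, together with their derivatives. Hence
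\[
q_T\to\int_0^m\Big(\frac{m_{xx}s^2}{4m^4}+\frac{3m_x^2s}{8m^4}-\frac{5m_x^2s^2}{8m^5}\Big)ds
=\frac{m_{xx}}{12m}-\frac{m_x^2}{48m^2}=\frac{X_x+X^2}9\,.
\]
Thus $V+q_T\to U$ boundedly, and the theorem follows.\qed

\subsection{An estimate for $\gamma=3$}
The next result is needed only for \eqref{large}.

\begin{theorem}\label{three}
Let $U\in C_0^\infty(\R^n,\R)$ and $X\in C_0^\infty(\R^n,\R^n)$, $n\ge1$. Then with $q=\frac16(\dv X+|X|^2)$ we have
\[
\tr(-\Delta+q-U)_-^3\le\Lc_{3,n}\int U_+^{3+\frac n2}dx\,.
\]
\end{theorem}

\noindent{\bf Proof.}
Let $H=-\Delta+q-\alpha U$. Fix $j$, and let $\nu_a$ be the spectral measure of $\partial_ju_a$. From $(H+\lambda_a)x_ju_a=-2\partial_ju_a$ we get $\nu_a(\{-\lambda_a\})=0$ and $\int(E+\lambda_a)^{-1}d\nu_a=1/4$. Therefore
\[
\sum_a\Big(\lambda_a^2\|\partial_ju_a\|^2-\frac{\lambda_a^3}6\Big)=\sum_a\int\Big(\lambda_a^2-\frac{2\lambda_a^3}{3(E+\lambda_a)}\Big)d\nu_a(E)\ge\frac16\|[\partial_j,H_-]\|_{\rm HS}^2\,.
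\]
Indeed, for $E\ge0$ the integrand is at least $\lambda_a^2/3$. For $E=-\lambda_b$ its symmetrization in $a,b$ equals $(\lambda_a-\lambda_b)^2/6$.

Let $k$ be the kernel of $H_-$ and $\rho(x)=\int|k(x,y)|^2dy=\sum\lambda_a^2|u_a(x)|^2$. Then $\partial_j\rho=2\re\int\bar k\,(\partial_{x_j}+\partial_{y_j})k\,dy$, so $\|\partial_j\sqrt\rho\|\le\|[\partial_j,H_-]\|_{\rm HS}$. Summing over $j$ and using \eqref{fisher}, we obtain
\[
\frac{\alpha^{4+\frac n2}}3\,\frac d{d\alpha}\big(\alpha^{-3-\frac n2}\tr H_-^3\big)=\sum_a\Big(\lambda_a^2\|\nabla u_a\|^2-\frac n6\lambda_a^3\Big)+\int q\rho\ \ge0\,.
\]
As in \cite{St}, the claim now follows from Weyl's formula for $\alpha\to\infty$.\qed

\subsection{A remainder term for $\gamma=3/2$ and $d\ge2$}
For $j\in\mathbb Z$ put
\[
M_j=r^j,\qquad\tau_jV=(V\wedge M_{j+1})\vee M_{j-1},\qquad g_j(V)=M_j^{\frac{d-1}2}G_{M_j}(\tau_jV)\,.
\]

\begin{theorem}\label{rem}
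Let $d\ge2$. There is a constant $c=c(d)>0$ such that all bounded $V\ge0$ with compact support in $\R^d$ satisfy
\[
\tr(H_V)_-^{3/2}\le\Lc_{3/2,d}\int V^{\frac{3+d}2}dx-c\sum_{j\in\mathbb Z}g_j(V)\,.
\]
\end{theorem}

\noindent{\bf Proof.}
First let $V$ be a function of one variable. Let $t\ge0$, $v=V-t$ and $W(\sigma)=\Lc_{2,1}\sigma_+^{5/2}$. Put $\rho=2\sum(\lambda_a-t)_+|u_a|^2$. By convexity, $\tr(H_v)_-^2\le\tr(H_{V'})_-^2+\int(v-V')\rho$ for any $V'\in C_0^\infty$.

We take $V'=U-\frac19(X'+X^2)$, apply Theorem \ref{one}, and optimize over $X$ by \eqref{fisher}. Then we let $U$ approach the non-negative solution of $W'(U)=\rho$. The result is
\[
-D_2(v)\ge\int_\R\Big(\int_{U(x)}^{v(x)}(v(x)-\sigma)W''(\sigma)\,d\sigma+\frac19\big|(\sqrt\rho)'\big|^2\Big)dx\,.
\]

Consider those $j$ for which $M_{j-1}\ge2t$. The intervals $(M_{j-1}-t,M_{j+1}-t)$ cover each point at most twice, and on the $j$-th of them $\sigma$ is comparable with $M_j$. Since $W''(\sigma)$ and $\rho$ are multiples of $\sigma_+^{1/2}$ and $U^{3/2}$, the integrand is at least a constant times
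\[
\sum_{M_{j-1}\ge2t}M_j^{1/2}\Big(|\tau_jV-\tau_j(U+t)|^2+M_j^{-1}\big|(\tau_j(U+t))'\big|^2\Big)\,.
\]
Thus $-D_2(V-t)\gtrsim\sum_{M_{j-1}\ge2t}M_j^{1/2}G_{M_j}(\tau_jV)$. If $d=2$ we put $t=0$. If $d\ge3$ we integrate against $t^{d/2-2}dt$, as in \cite{AL}. In both cases we arrive at the one-dimensional inequality
\[
\tr\Big(-\frac{d^2}{dx^2}-V\Big)_-^{1+\frac d2}\le\Lc_{1+d/2,1}\int V^{\frac{3+d}2}dx-c\sum_jM_j^{\frac{d-1}2}G_{M_j}(\tau_jV)\,.
\]

We insert this into \eqref{lift} with $\gamma=3/2$, $k=d-1$ and $y=x_i$, and average over $i=1,\dots,d$. Since
\[
\sum_{i=1}^d\frac{\xi_i^2}{M+\xi_i^2}\ge\frac{|\xi|^2}{M+|\xi|^2}\,,
\]
the theorem follows.\qed

\section{Lieb-Thirring estimates with classical constants for $\gamma<3/2$}

\subsection{Sharp constants in dimensions $d\ge2$}
We can now prove our main result.

\begin{theorem}\label{main}
For every $d\ge2$ there exists $\gamma_d<3/2$ such that
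\[
\tr(-\Delta-V)_-^\gamma\le\Lc_{\gamma,d}\int_{\R^d}V_+^{\gamma+\frac d2}dx
\]
for all $\gamma\ge\gamma_d$ and all real $V\in L^{\gamma+\frac d2}(\R^d)$. Thus $L_{\gamma,d}=\Lc_{\gamma,d}$ for $\gamma\ge\gamma_d$.
\end{theorem}

\noindent{\bf Proof.}
In view of \cite{LW} we may assume that $\gamma=3/2-\epsilon$ with $0<\epsilon\le1/8$. By the variational principle it is enough to consider bounded $V\ge0$ with compact support. Put
\[
a_k=D_{3/2}(V\wedge M_k)\,,\qquad b_k=D_\gamma(V\wedge M_k)\,,\qquad g_j=g_j(V)\,.
\]
We apply Theorem \ref{layer} and Remark 1.5 to the potential $M_j^{-1}(V\wedge M_{j+1})(x/\sqrt{M_j})$. After scaling back this gives
\begin{equation}\label{A}
b_{j+1}-b_j\le M_j^{-\epsilon}(a_{j+1}-a_j)+C\epsilon M_j^{-\epsilon}g_j\,.
\end{equation}
For $j<k$ we have $\tau_j(V\wedge M_k)=\tau_jV$. Hence Theorem \ref{rem} gives
\begin{equation}\label{B}
a_k\le-c\sum_{j<k}g_j\,.
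\end{equation}
The constants $C$ and $c$ depend only on $d$.

For large $k$ the numbers $a_k$ are constant, $b_k=D_\gamma(V)$ and $g_k=0$. As $k\to-\infty$, each of $b_k$ and $M_k^{-\epsilon}a_k$ is $O(M_k^{\gamma+d/2})$ by \eqref{LT}. The same is true for $M_k^{-\epsilon}g_k$, because $V$ has compact support. So we may sum \eqref{A} over $j$ and then sum by parts. Using \eqref{B} we find
\begin{align*}
D_\gamma(V)&\le\sum_k\big(M_{k-1}^{-\epsilon}-M_k^{-\epsilon}\big)a_k+C\epsilon\sum_jM_j^{-\epsilon}g_j\\
&\le-c\sum_jg_j\sum_{k>j}\big(M_{k-1}^{-\epsilon}-M_k^{-\epsilon}\big)+C\epsilon\sum_jM_j^{-\epsilon}g_j\\
&=-(c-C\epsilon)\sum_jM_j^{-\epsilon}g_j\,.
\end{align*}
The theorem follows with $\gamma_d=3/2-\min(1/8,\,c/C)$.\qed

\subsection{The kinetic energy inequality with a gradient term}
Let $0\le\Xi\le1$ be an operator of finite rank in $L^2(\R^d)$, with range in $H^1$ and density $\rho$. Put
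\[
T=\tr(-\Delta)\Xi\,,\qquad F=F(\rho)=K_d\int\rho^{1+\frac2d},\qquad I=\int|\nabla\sqrt\rho|^2.
\]
Recall that for $a>0$
\begin{equation}\label{dual}
\sup_{U\ge0}\big(U\rho-aW_1(U)\big)=a^{-\frac2d}K_d\,\rho^{1+\frac2d}\,.
\end{equation}
For $a=1$ the supremum is attained at $U_\rho=(1+\frac2d)K_d\rho^{2/d}$. If $T\ge a^{-2/d}F$ holds for all projections $\Xi$, then $L_{1,d}\le a\Lc_{1,d}$.

The quantities $T$, $F$ and $I$ depend continuously on an orthonormal system in $H^1$. In the two proofs below we may therefore assume that $\Xi$ projects onto the span of orthonormal functions $u_1,\dots,u_N\in C_0^\infty(\R^d)$.

\begin{theorem}\label{kin}
For every $d\ge1$ there is a constant $C_d$ such that \eqref{TFW} holds for all finite orthonormal systems in $H^1(\R^d)$.
\end{theorem}

\noindent{\bf Proof.}
Following \cite{SS} we localize according to the size of $\rho$. Put $U=U_\rho$. Let $\chi_j=\cos\frac\pi2(\log_rU-j)$ on the set $\Omega_j=\{M_{j-1}<U<M_{j+1}\}$, and $\chi_j=0$ elsewhere. Where $\rho>0$ we have $\sum\chi_j^2=1$ and $\rho\sum|\nabla\chi_j|^2\lesssim|\nabla\sqrt\rho|^2$. By the IMS formula it suffices to show that
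\begin{equation}\label{piece}
\sum_n\|\nabla(\chi_ju_n)\|^2\ge K_d\int\chi_j^2\rho^{1+\frac2d}-C\int_{\Omega_j}|\nabla\sqrt\rho|^2.
\end{equation}

By scaling we may take $j=0$. Choose a period cell which contains the supports of the $u_n$ in its interior. These functions then satisfy all Bloch conditions. Let $U_0$ be the periodic extension of $\tau_0U$, and let $V=SU_0$. We have
\[
\|\nabla\chi_0^2\|^2+\|V-U_0\|^2\lesssim\|\nabla U_0\|^2\lesssim\int_{\Omega_0}|\nabla\sqrt\rho|^2.
\]
We use $H_V\ge-(H_V)_-$ and Bessel's inequality for each $\theta$, and then Theorem \ref{narrow}(ii). This gives
\[
\sum_n\|\nabla(\chi_0u_n)\|^2-\int\chi_0^2V\rho\ge-\int\chi_0^2\,n_1[V]\ge-\int\chi_0^2W_1(V)-C\|\nabla U_0\|^2.
\]
On $\Omega_0$ we have $\rho=W_1'(U_0)$, and hence $V\rho-W_1(V)\ge K_d\rho^{1+2/d}-C|V-U_0|^2$. This proves \eqref{piece}.\qed

\subsection{The constants $L_{1,d}$ in high dimensions}

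\begin{theorem}\label{high}
For every $d\ge3$ we have $L_{1,d}<\frac2{\sqrt3}\Lc_{1,d}$. Moreover, there is an absolute constant $C$ such that
\[
\Lc_{\gamma,d}\le L_{\gamma,d}\le\big(1+Cd^{-1/2}\big)\Lc_{\gamma,d}\qquad\text{for all}\quad\gamma\ge1,\ d\ge1\,.
\]
\end{theorem}

\noindent{\bf Proof.}
In this proof $C$ denotes absolute constants. We apply \eqref{lift1} to $V=U-c\,(\dv_yX+|X|^2)$, where $U$ and $X$ are smooth and compactly supported in $\R^d$. If $d\ge3$, we take $k=d-1$, $c=1/9$ and use Theorem \ref{one}. If $d\ge5$, we can also take $k=4$, $c=1/6$ and use Theorem \ref{three}. In both cases
\[
T-\int V\rho\ge-\tr(H_V)_-\ge-\frac2{\sqrt3}\int W_1(U)\,.
\]
We optimize by \eqref{fisher} and \eqref{dual}, and average over the choice of the coordinates $y$. This gives
\begin{equation}\label{gain}
T\ge\Big(\frac34\Big)^{1/d}F+\frac I{9d}\quad(d\ge3)\,,\qquad T\ge\Big(\frac34\Big)^{1/d}F+\frac I{30}\quad(d\ge5)\,.
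\end{equation}
A convex combination of the first inequality and \eqref{TFW} eliminates $I$. The resulting constant is larger than $(3/4)^{1/d}$, which proves the first assertion.

Next we show for $d\ge5$ that every $0\le\Xi\le1$ as above with $U_\rho\le M$ satisfies
\begin{equation}\label{coh}
T\ge F-\frac2d\sqrt{MI\tr\Xi}\,.
\end{equation}
We use coherent states \cite{L}, but in one variable only. Choose the variable $x_1$ so that $\|\partial_1\sqrt\rho\|^2\le I/d$, and call the other variables $y$. Let $g^2$ be the centred Gaussian density of variance $v$ on $\R$. The partial expectation of $\Xi$ in the state $e^{i\xi x_1}g(x_1-z)$ is an operator $0\le\Xi_{z,\xi}\le1$ in $L^2(\R^{d-1})$. For $U\ge0$ we have
\begin{align*}
T+\frac{\tr\Xi}{4v}-\int U\,e^{\frac v2\partial_1^2}\rho&=\iint\tr\big[(\xi^2-\Delta_y-U(z,\cdot))\,\Xi_{z,\xi}\big]\frac{dz\,d\xi}{2\pi}\\
&\ge-\Lc_{1,1}\int\tr(-\Delta_y-U(z,\cdot))_-^{3/2}dz\ge-\int W_1(U)\,,
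\end{align*}
where the last step is the theorem of \cite{LW}. Hence $T+\tr\Xi/4v\ge F(\rho^{(v/2)})$, where $\rho^{(t)}=e^{t\partial_1^2}\rho$.

The heat flow increases neither $\max\rho$ nor the convex functional $\|\partial_1\sqrt\rho\|^2$. Therefore
\[
-\frac d{dt}F(\rho^{(t)})=\frac8d\int U_{\rho^{(t)}}\Big|\partial_1\sqrt{\rho^{(t)}}\Big|^2\le\frac{8MI}{d^2}\,.
\]
Thus $T\ge F-\tr\Xi/4v-4vMI/d^2$, and the optimal $v$ gives \eqref{coh}.

To remove the bound $M$, let $\chi$ equal $\sin\frac\pi2t$ on $[0,1]$, $1$ on $[1,d]$, $\cos\frac\pi2(t-d)$ on $[d,d+1]$, and $0$ elsewhere. Put $\chi_j=\chi(\log\rho-jd-t_0)$. We apply \eqref{coh} to $\chi_j\Xi\chi_j$, with $M$ equal to the supremum of $U_\rho$ on $\{\chi_j\ne0\}$. On this set $U_\rho$ varies at most by a factor $e^4$. Hence the sum over $j$ of the numbers $M\tr\chi_j\Xi\chi_j$ is at most $CF$. The gradient terms of the pieces add up to at most $(1+\pi^2)I$.

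The remaining errors arise only where two of the $\chi_j$ overlap. There
\[
\rho\sum_j|\nabla\chi_j|^2=\pi^2|\nabla\sqrt\rho|^2\,,\qquad\sum_j\chi_j^{2+\frac4d}\ge2^{-\frac2d}\ge1-\frac2d\,.
\]
A given point lies in an overlap for a fraction $1/d$ of the values $t_0\in[0,d]$. We sum over $j$, use the IMS formula and the Cauchy-Schwarz inequality, and average over $t_0$. We obtain
\[
T\ge F-\frac{2F}{d^2}-\frac{\pi^2I}d-\frac Cd\sqrt{FI}\,.
\]

If $T\le F$, then the second inequality in \eqref{gain} gives $I\le CF/d$. In any case, therefore, $T\ge(1-Cd^{-3/2})F$. For large $d$ this implies
\[
L_{1,d}/\Lc_{1,d}\le\big(1-Cd^{-3/2}\big)^{-d/2}\le1+C'd^{-1/2}.
\]
The finitely many other dimensions are covered by enlarging $C'$, and the exponents $\gamma>1$ by \cite{AL}.\qed

\end{document}
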